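\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=15cm,textheight=22cm,centering]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{{\rm X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
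\newcommand{\vol}{{\rm vol}}
\newcommand{\dd}{\,{\rm d}}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}
\title[A prime number theorem for skew products]{A prime number theorem for skew products\\ on a torus and a nilmanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a sufficiently smooth skew product on a torus and a nilmanifold is ergodic, then all its orbits are equidistributed at prime times. The rotation, the dimensions and the step of the nilmanifold are arbitrary, and no symmetry or zero mean condition is imposed. This contains the prime number theorems of Green and Tao for nilrotations and of Kanigowski, Lema\'nczyk and Radziwi\l\l\ for analytic skew products on the $2$-torus. If the skew product is minimal but not ergodic, we show that all prime orbits are dense, while the averages along primes diverge on a residual set.
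\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be a homeomorphism of a compact metric space $X$. Sarnak's conjecture \cite{Sarnak} predicts that the M\"obius function $\mu$ does not correlate with any sequence $f(T^nx)$, $f\in C(X)$, when the flow $(X,T)$ has zero entropy. Behind it lies the problem of describing the orbits at prime times. For a flow whose powers have a unique invariant probability measure $\fm$, one hopes for the

\noindent{\bf Prime number theorem}:
\[
\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\le N}f(T^px)=\int_Xf\dd\fm,\qquad\forall\ f\in C(X),\ \forall\ x\in X.
\]
This is known for far fewer flows than M\"obius disjointness. The usual proofs of disjointness discard the integers without small prime factors, and so say nothing about primes.

Skew products over rotations are a basic test for both problems. For the map $(t,y)\mapsto(t+\alpha,y+h(t))$ of $\T^2$, M\"obius disjointness for all $\alpha$ goes back to Liu and Sarnak \cite{LS}. Their assumptions on $h$ were weakened in \cite{Wang,HWY,KLR1}, and finally to $C^{1+\varepsilon}$-smoothness by de Faveri \cite{Faveri}. Huang, Liu and Wang \cite{HLW} replaced the fibre by the Heisenberg nilmanifold. Lau and Ma \cite{LM} recently removed a symmetry condition from their theorem, keeping a zero mean condition.

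Two prime number theorems are known in this setting. Green and Tao \cite[Section~7]{GT} proved one for nilrotations. Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR2} proved one for uniquely ergodic skew products on $\T^2$ with $h$ analytic and of zero mean, and showed that it can fail for continuous $h$. They asked whether $C^\infty$-smoothness suffices, and whether the averages along primes converge without unique ergodicity.

In this paper we answer both questions, for an arbitrary torus in the base and an arbitrary nilmanifold in the fibre. Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$. For $\alpha\in\T^d$ and $A:\T^d\to G$, the skew product on $\X=\T^d\times\Gamma\backslash G$ is
\begin{equation}\label{S}
S:(t,\Gamma g)\mapsto(t+\alpha,\Gamma gA(t)).
\end{equation}
It preserves the Haar probability measure $\vol$. The flows of \cite{HLW,LM} have $d=1$ and $G$ the Heisenberg group. Let $\Lambda$ be the von Mangoldt function and put
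\[
\Lambda_w(n)=\frac W{\varphi(W)}1_{(n,W)=1},\qquad W=\prod_{p\le w}p.
\]
Our first theorem says that the orbits of $S$ do not distinguish $\Lambda$ from this periodic model. The other two are deduced from it.

\begin{theorem}\label{comp}
There is an integer $s=s(d,G,\Gamma)$ such that for every $\alpha\in\T^d$, every $A\in C^s(\T^d,G)$ and every $f\in C(\X)$,
\[
\lim_{w\to\infty}\limsup_{N\to\infty}\ \sup_{x\in\X}\Big|\frac1N\sum_{n\le N}\big(\Lambda(n)-\Lambda_w(n)\big)f(S^nx)\Big|=0.
\]
\end{theorem}

\begin{theorem}\label{pnt}
In the setting of Theorem~\ref{comp}, suppose that $S$ is ergodic with respect to $\vol$. Then for every $f\in C(\X)$, uniformly in $x\in\X$,
\begin{equation}\label{avg}
\frac1{\pi(N)}\sum_{p\le N}f(S^px)\longrightarrow\int_\X f\dd\vol\qquad(N\to\infty).
\end{equation}
\end{theorem}

\begin{theorem}\label{minimal}
In the setting of Theorem~\ref{comp}, suppose that $S$ is minimal.
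\begin{enumerate}
\item[(i)] For every $x\in\X$ and every nonempty open $O\subset\X$, the set $\{p:S^px\in O\}$ has positive lower density in the primes.
\item[(ii)] If $S$ is not ergodic with respect to $\vol$, then for some $f\in C(\X)$ the averages in \eqref{avg} diverge for a residual set of $x$.
\end{enumerate}
\end{theorem}

\begin{remark}
Ergodic examples exist on every $\T\times\Gamma\backslash G$, even among the smooth limits of conjugates of rotations of the base \cite{AFK}. Theorem~\ref{minimal} applies to Furstenberg's analytic minimal non-ergodic flow \cite{Fu}. Density of prime orbits for such flows on $\T^2$ was announced in \cite{KLR2}. Our value of $s$ is large: we do not reach the $C^{2+\varepsilon}$-smoothness that \cite{LM} allows for M\"obius disjointness.
\end{remark}

\begin{remark}
Skew products on $\T^2$ of degree $D\ne0$ are also covered. Take
\[
A(t)=\left(\begin{smallmatrix}1&D\alpha&h(t)\\&1&1\\&&1\end{smallmatrix}\right)\quad\mbox{and the points}\quad
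\left(t,\Gamma\left(\begin{smallmatrix}1&Dt&y\\&1&0\\&&1\end{smallmatrix}\right)\right).
\]
These points form an invariant torus on which $S$ acts by $(t,y)\mapsto(t+\alpha,y+Dt+h(t))$. For irrational $\alpha$ and $h\in C^s$ all powers of this map are uniquely ergodic \cite{Fu}, so Theorem~\ref{comp} gives its prime number theorem.
\end{remark}

Our proof does not look for cancellation in the sums $\sum_nf(S^{mn}x)f(S^{m'n}x)$ of Vinogradov's method. We conjugate away the non-resonant part of $A$, as in \cite{HLW,LM}, but at many scales at once. This gives a sparse set $\cH$ of steps along which all orbits have polynomial complexity, a property which combines the rigidity of \cite{KLR1} with the complexity of \cite{HWY}. The main new point is that the sets $\{q:mq\in\cH\}$ spread out as $m$ varies. As a result, a bilinear sum is bounded by a Gowers norm of its \emph{coefficients} (Lemma~\ref{bil}). We then use the Gowers uniformity of the primes in short intervals, due to Matom\"aki, Shao, Tao and Ter\"av\"ainen \cite{MSTT}. A quantitative form of that theorem has recently been given in \cite{Ter}; we need only the qualitative one.

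\noindent\textbf{Notation.}
We put $e(y)=e^{2\pi iy}$, and $\|y\|$ is the distance from $y$ to $\Z$. The symbol $\E$ denotes an average, $n\sim Y$ means $Y<n\le2Y$, and $*$ is Dirichlet convolution for arithmetic functions. The divisor function is $\tau$, and $\tau_y(n)=\#\{1\le l\le y:l\mid n\}$ for $n\in\Z$. The Ramanujan sum is $c_r(n)=\sum_{b\in(\Z/r\Z)^\times}e(bn/r)$. An estimate containing $\varepsilon$ holds for each $\varepsilon>0$, with a constant depending on $\varepsilon$. No constant depends on the point $x$.

\noindent\textbf{Organization.}
Section~2 deals with uniformity norms. Section~3 prepares estimates for orbits, Ramanujan sums and sieve weights. Theorem~\ref{comp} is proved in Sections~4--6, and Theorems~\ref{pnt} and~\ref{minimal} in Section~7. Section~8 contains a lemma used in Section~4.

\section{Uniformity and structured functions}\label{s2}

The functions in this section are real-valued, and $k\ge2$ is a fixed integer.

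\subsection{Gowers norms}
On a finite abelian group $Z$, the Gowers norm is given by
\[
\|b\|_{U^k(Z)}^{2^k}=\E_{n\in Z,\,h\in Z^k}\prod_{\omega\in\{0,1\}^k}b(n+\omega\cdot h).
\]
For an interval $J$, we put $\|b\|_{U^k(J)}=\|b1_J\|_{U^k(Z)}/\|1_J\|_{U^k(Z)}$, where $Z$ is any cyclic quotient of $\Z$ of order at least $4|J|$. We refer to \cite[Appendices B and C]{GT2} for the Gowers--Cauchy--Schwarz inequality and for the following generalized von Neumann inequality. If $P$ is prime, $1\le l\le k$, the linear forms $\psi_0,\dots,\psi_l$ on $(\Z/P\Z)^2$ are pairwise independent, and $|b_i|\le1$, then
\begin{equation}\label{gvn}
\Big|\E_{n,q\in\Z/P\Z}\prod_{i=0}^lb_i(\psi_i(n,q))\Big|\le\|b_0\|_{U^k(\Z/P\Z)}.
\end{equation}

Let $Y$ be a large power of $2$, and let $Y_0$ be the power of $2$ in $[Y^{3/4},2Y^{3/4})$. Cut $(Y,2Y]$ into intervals $J$ of length $Y_0$, called \emph{cells}. For functions on $(Y,2Y]$ we write
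\[
\langle a,b\rangle=\E_{n\sim Y}a(n)b(n),\qquad\|b\|_1=\E_{n\sim Y}|b(n)|,\qquad\|b\|_{U^k}=\E_J\|b\|_{U^k(J)}.
\]
The next statement is \cite[Theorem 1.5(i)]{MSTT}, applied to each cell.

\begin{proposition}\label{mstt}
We have $\lim_{w\to\infty}\limsup_{Y\to\infty}\|\Lambda-\Lambda_w\|_{U^k}=0$.
\end{proposition}

\subsection{Structured functions}
We use duality in the manner of Gowers \cite{Gow} and Zhao \cite{Zhao}. A \emph{dual function} on $Z=\Z/4Y_0\Z$ is one of the form
\[
\phi(n)=\E_{h\in Z^k}\prod_{\omega\ne0}g_\omega(n+\omega\cdot h),\qquad|g_\omega|\le1.
\]
A product of two dual functions is an average of dual functions, as one sees by writing the second variable of averaging as $h+u$ and fixing $u$. Let $\cT$ be the set of functions on $(Y,2Y]$ that agree on each cell with a convex combination of dual functions. It is compact, convex, symmetric and closed under multiplication. Put $[b]=\max_{\phi\in\cT}\langle b,\phi\rangle$. Then
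\begin{equation}\label{weak}
[b]\le\|b\|_1,\qquad[b]\ll\|b\|_{U^k},\qquad\mbox{and}\quad\|b\|_{U^k}^{2^k}\ll[b]\quad\mbox{if }|b|\le1.
\end{equation}
The second bound is the Gowers--Cauchy--Schwarz inequality. For the third, take $g_\omega=b1_J$ on the cell $J$.

We call a function $E$ on $(Y,2Y]$ \emph{$C$-structured} (of order $k$) if $|E|\le C$ and
\begin{equation}\label{str}
|\langle b,E\rangle|\le C\big([b]+Y^{-1}\big)^{1/C}\qquad\mbox{whenever }|b|\le1.
\end{equation}

\begin{lemma}\label{alg}
Let $E$ be $C$-structured.
\begin{enumerate}
\item[(i)] There is $C'=C'(C)$ such that for every $\delta\in[Y^{-1/C'},\frac12]$ some $\phi\in\delta^{-C'}\cT$ satisfies $\|E-\phi\|_1\le\delta$.
\item[(ii)] A fixed polynomial in $C$-structured functions is $C''$-structured, where $C''$ depends only on $C$ and the polynomial.
\end{enumerate}
\end{lemma}

\begin{proof}
By the minimax theorem,
\[
\min_{\phi\in\delta^{-C'}\cT}\|E-\phi\|_1=\max_{|b|\le1}\big(\langle b,E\rangle-\delta^{-C'}[b]\big).
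\]
Let $C'$ be large. If $[b]\le\frac12(\delta/C)^C$, then $\langle b,E\rangle\le\delta$ by \eqref{str}. Otherwise $\langle b,E\rangle\le C\le\delta^{-C'}[b]$. This proves (i).

Conversely, a bounded function with property (i) is structured: take $\delta=([b]+Y^{-1})^{1/(C'+1)}$ when this is at most $\frac12$. Property (i) passes to products, since
\[
E_1E_2-\phi_1\phi_2=(E_1-\phi_1)E_2+\phi_1(E_2-\phi_2)
\]
and we may approximate $E_1$ within $\delta$ and $E_2$ within $\delta^{C'+1}$. This gives (ii).
\end{proof}

\section{Some preparation}

\subsection{Complexity of orbits}
We realize $G$ as a group of upper unitriangular matrices, with Lie algebra $\fg$, and write $|\cdot|$ for the operator norm. Then $\exp$, $\log$ and inversion are polynomial maps. A product of $n$ unitriangular matrices of norm at most $B$ has norm at most $(2nB)^{O(1)}$, with an exponent depending only on their size. Give $\Gamma\backslash G$ the metric induced by a left-invariant Riemannian metric. The distance from $\Gamma g$ to $\Gamma gg'$ is then $O(|g'-1|)$.

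A family of sequences in $[-1,1]$ has \emph{complexity exponent} $C$ if for every integer $L\ge2$ there is a set $\cV\subset[-1,1]^L$ with $|\cV|\ll L^C$ such that the first $L$ terms of each sequence agree, up to $O(1/L)$, with those of some $v\in\cV$.

\begin{lemma}\label{cplx}
Let $f$ be Lipschitz, on $\X$ in (i) and on $\Gamma\backslash G$ in (ii), with values in $[-1,1]$.
\begin{enumerate}
\item[(i)] If $A$ is $C^1$, the sequences $(f(S^jx))_{j\ge1}$, $x\in\X$, have a complexity exponent depending only on $d$ and $G$.
\item[(ii)] The sequences $(f(\Gamma P(j)))_{j\ge1}$, where the entries of $P:\Z\to G$ are polynomials of degree at most $D$, have a complexity exponent depending only on $G,\Gamma,D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $S^j(t,\Gamma g)=(t+j\alpha,\Gamma gA^{(j)}(t))$, where
\[
A^{(j)}(t)=A(t)A(t+\alpha)\cdots A(t+(j-1)\alpha).
\]
This matrix, its inverse and its first derivatives are $\ll j^{O(1)}$. So $S^j$ has Lipschitz constant $\ll j^{O(1)}$, and (i) follows by taking a net in $\X$.

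For (ii), use Mal'cev coordinates $g=\exp(y_1X_1)\cdots\exp(y_mX_m)$ in which $\Gamma$ is $\Z^m$; see \cite[Sections 1.2 and 5.1]{CG}. The coordinates of $P(j)$ are polynomials of bounded degree. Left multiplication by $\exp(yX_i)$ fixes $y_1,\dots,y_{i-1}$, adds $y$ to $y_i$, and changes the other coordinates polynomially. Multiply $P(j)$ on the left by $\exp(Q_i(j)X_i)\in\Gamma$ for $i=1,\dots,m$ in turn, with suitable $Q_i\in\Z[j]$. This keeps the degrees bounded and brings all coefficients into $[0,1)$. For $j\le L$, the value $f(\Gamma P(j))$ is a function of these boundedly many coefficients with Lipschitz constant $\ll L^{O(1)}$. Again we take a net.
\end{proof}

\subsection{Ramanujan expansions}
Since $1_{l\mid n}=l^{-1}\sum_{r\mid l}c_r(n)$, a finitely supported $\beta$ satisfies
\[
1*\beta=\sum_r\widetilde\beta(r)c_r,\qquad\mbox{where}\quad\widetilde\beta(r)=\sum_{r\mid l}\frac{\beta(l)}l.
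\]
We also note that
\begin{equation}\label{conv}
\widetilde{\beta_1*\beta_2}(r)=\sum_l\frac{\beta_1(l)}l\,\widetilde{\beta_2}\Big(\frac r{(r,l)}\Big).
\end{equation}
For an integer $R\ge1$, an \emph{$R$-block} is a function $\gamma=\sum_{r\sim R}\gamma_rc_r$ with real coefficients $|\gamma_r|\le1/R$.

\begin{lemma}\label{block}
Let $\gamma$ be an $R$-block and fix an integer $K\ge2$.
\begin{enumerate}
\item[(i)] We have $|\gamma|\le2\tau_{2R}$, and $\sum_{n\le y}\tau_{2R}(n)^K\ll yR^\varepsilon$ for $y\ge1$.
\item[(ii)] For every interval $J$ and all integers $h_1,\dots,h_K$,
\[
\sum_{n\in J}\prod_{i=1}^K\gamma(n+h_i)\ll|J|R^{\varepsilon-1}\prod_{i=2}^K\tau_{2R}(h_i-h_1)+R^K.
\]
\item[(iii)] If $R^{2^k+1}\le Y_0$, then $[\gamma]\ll R^{-2^{-k-1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\gamma=1*\beta$ with $\beta(l)=l\sum_{l\mid r}\mu(r/l)\gamma_r$. This is bounded by $2$ and supported on $l\le2R$. Also $\sum_{l_1,\dots,l_K\le2R}{\rm lcm}(l_1,\dots,l_K)^{-1}\ll R^\varepsilon$ by the divisor bound. This proves (i).

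In (ii), expanding every factor in this way shows that the sum is $|J|$ times the mean over a period, plus $O(R^K)$. To find the mean we expand only the factors with $i\ge2$. The conditions $l_i\mid n+h_i$, if compatible, define a class $a$ modulo $Q={\rm lcm}(l_2,\dots,l_K)$. The mean of $c_r(n+h_1)1_{n\equiv a\,(Q)}$ is $1_{r\mid Q}\,c_r(a+h_1)/Q$. Since $(l_i,a+h_1)$ divides $h_i-h_1$, the number $(Q,a+h_1)$ divides $\Delta=\prod_{i\ge2}(h_i-h_1)$. So $|c_r(a+h_1)|\le(r,a+h_1)\le(r,\Delta)$ when $r\mid Q$. The mean is therefore
\[
\ll\frac1R\sum_{r\sim R}(r,\Delta)\sum_{r\mid Q,\ Q\le(2R)^K}\frac{\tau(Q)^K}Q\ll R^{\varepsilon-1}\tau_{2R}(\Delta),
\]
which gives (ii).

For (iii), apply (ii) with the shifts $\omega\cdot h$ and sum over $h\in[-Y_0,Y_0]^k$. By H\"older's inequality and (i), the average of $\prod_{\omega\ne0}\tau_{2R}(\omega\cdot h)$ is $O(R^\varepsilon+R^{2^k}/Y_0)$. Hence $\|\gamma\|_{U^k(J)}^{2^k}\ll R^{-1/2}$ on every cell, and \eqref{weak} applies.
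\end{proof}

\subsection{Sieve weights}
Selberg's majorant is
\[
\nu_z=\frac1{\mathcal G(z)}\Big(\sum_{r\le z}\frac{\mu(r)}{\varphi(r)}c_r\Big)^2,\qquad\mathcal G(z)=\sum_{r\le z}\frac{\mu^2(r)}{\varphi(r)}\ge\log z.
\]
It equals $\mathcal G(z)$ at the integers with no prime factor up to $z$. We need its Ramanujan expansion (cf.\ \cite{RR}). From $c_p^2=(p-2)c_p+p-1$ we get $\nu_z=\sum_{r\le z^2}\nu_{z,r}c_r$, where $r$ is squarefree and
\[
\nu_{z,r}=\sum_{r=r_1r_2r_3}\frac{\mu(r_1r_2)}{\varphi(r_1r_2)}\prod_{p\mid r_3}\frac{p-2}{(p-1)^2}\cdot\Bigg(\frac1{\mathcal G(z)}\sum_{\substack{l\le z/(r_3\max(r_1,r_2))\\(l,r)=1}}\frac{\mu^2(l)}{\varphi(l)}\Bigg).
\]
The last bracket lies in $[0,1]$ and tends to $\varphi(r)/r$ as $z\to\infty$. Thus
\begin{equation}\label{selb}
\nu_{z,r}\ll r^{\varepsilon-1},\qquad\lim_{z\to\infty}\nu_{z,r}=\frac{\mu(r)}{\varphi(r)},\qquad\mbox{while}\quad\Lambda_w=\sum_{r\mid W}\frac{\mu(r)}{\varphi(r)}c_r.
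\end{equation}

Next fix a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Fix $\kappa>0$, let $N^\kappa\le U\le N^{1/2}$, and define
\begin{equation}\label{theta}
\lambda(l)=\mu(l)\chi\Big(\frac{\log l}{\log U}\Big),\qquad\theta=1*\lambda.
\end{equation}
Then $\theta(1)=1$, $\theta(m)=0$ for $1<m\le U$, and $|\theta|\le\tau$. The following properties are of a standard kind (cf.\ \cite{GKM}).

\begin{lemma}\label{sieve}
Let $U\le y\le N$.
\begin{enumerate}
\item[(i)] Let $0<\eta\le\frac14$ and let $N$ be large in terms of $\eta$. The sum of $|\theta(m)|$ over the $m\le y$ having a prime factor $p\le y^\eta$ is $O_\kappa(\eta y/\log N)$.
\item[(ii)] Uniformly in $r\ge1$, each of
\[
\widetilde\lambda(r),\qquad\widetilde{\lambda\log}(r)+\frac{\mu(r)}{\varphi(r)},\qquad\sum_{1<m\le y,\ r\mid m}\frac{\theta(m)}m
\]
is $O(r^{\varepsilon-1}\log^{-10}N)$.
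\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fourier inversion of $\chi$ gives
\[
|\theta(m)|\ll\int_\R\frac{g_t(m)}{(2+|t|)^5}\dd t,\qquad g_t(m)=\prod_{p\mid m}\min\Big(2,\frac{|t|\log p}{\log U}\Big).
\]
For $\sqrt y\le y'\le y$, the usual bound for non-negative multiplicative functions \cite[Theorem~01]{HT} yields
\[
\sum_{m\le y'}g_t(m)\ll\frac{y'}{\log y'}\exp\Big(\sum_{p\le y'}\frac{g_t(p)}p\Big)\ll(2+|t|)^2\frac{y'}{\log N}.
\]
Write $m=p^am'$ with $p\le y^\eta$ and $p\nmid m'$. As $\sum_{p\le y^\eta}g_t(p)/p\ll\eta|t|$, the terms with $p^a\le\sqrt y$ give the stated bound. There are only $O(y^{3/4})$ other values of $m$, and they are negligible.

(ii) The Siegel--Walfisz theorem gives $\sum_{l\le z,\,r\mid l}\mu(l)\ll_Bz\log^{-B}z$ for every $B$, uniformly in $r$. From the Dirichlet series,
\[
\sum_{r\mid l}\frac{\mu(l)}l=0,\qquad\sum_{r\mid l}\frac{\mu(l)\log l}l=-\frac{\mu(r)}{\varphi(r)}.
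\]
Now $\lambda-\mu$ is supported on $l>U$, and $\theta1_{m>1}=1*(\lambda-\mu)$. Partial summation in $l$ shows that all three quantities are $O_B(\log^{-B}N)$. They are also trivially $O(r^{\varepsilon-1}\log^2N)$. A weighted geometric mean of these two bounds gives the claim.
\end{proof}

\section{Initial steps for the proof of Theorem~\ref{comp}}

Since $\Lambda$ and $\Lambda_w$ have mean value $1$, we may assume that $f$ is Lipschitz with values in $[-1,1]$. On replacing $G,\Gamma,A$ by $\R^d\times G$, $\Z^d\times\Gamma$, $(\alpha,A)$, we may also assume that $f$ is a function on $\Gamma\backslash G$. We write
\[
F(n)=f(S^nx),\qquad F_N(n)=F(n)1_{n\le N}.
\]

\subsection{Linear sums}

\begin{lemma}\label{typeI}
There is $c_0=c_0(d,G)\in(0,\frac14)$ with the following property. If $\gamma_r$ are real numbers with $|\gamma_r|\le r^{c_0/2-1}$, then for all $y\le N$ and all integers $R\ge1$,
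\[
\sum_{n\le y}F(n)\sum_{R<r\le N^{c_0}}\gamma_rc_r(n)\ll NR^{-c_0/2}.
\]
\end{lemma}

\begin{proof}
Let $K\ge4$ be an even integer which is at least four times the exponent in Lemma~\ref{cplx}(i), and put $c_0=1/(5K)$. By dyadic decomposition it suffices to prove $\sum_{n\le y}\gamma(n)F(n)\ll NR^{-c_0}$ for an $R$-block $\gamma$ with $R\le N^{c_0}$. Take $L=\lceil2R^{1/K}\rceil$ and the corresponding set $\cV$, so that $|\cV|\ll R^{1/4}$. Averaging over shifts by $j\le L$ gives
\[
\sum_{n\le y}\gamma(n)F(n)\ll\sum_{n\le N}\max_{v\in\cV}\big|\E_{j\le L}\gamma(n+j)v(j)\big|+\frac{NR^\varepsilon}L+LR.
\]
There are $O(L^{K/2})$ tuples $(j_1,\dots,j_K)$ in which no value occurs exactly once. We use Lemma~\ref{block}(i) for these and Lemma~\ref{block}(ii) for the rest. This gives, for each $v$,
\[
\sum_{n\le N}\big|\E_{j\le L}\gamma(n+j)v(j)\big|^K\ll NR^\varepsilon(L^{-K/2}+R^{-1})+R^K\ll NR^{\varepsilon-1/2}.
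\]
Summing over $v$ and applying H\"older's inequality, we obtain the bound $NR^{\varepsilon-1/(4K)}$.
\end{proof}

In particular, if $\beta$ is supported in $[1,N^{c_0}]$ and $\widetilde\beta(r)\ll r^{\varepsilon-1}\log^{-2}N$, then
\begin{equation}\label{negl}
\sum_{n\le y}(1*\beta)(n)F(n)\ll N\log^{-2}N\qquad(y\le N).
\end{equation}

\subsection{Structured functions at primes}
Definition \eqref{str} involves only bounded test functions. We now pass to $\Lambda$ and $\nu_z$ without losing a logarithm.

\begin{lemma}\label{transfer}
Fix $k$, $C$ and $0<\eta\le2^{-k-3}$, and put $\nu=\nu_{Y^\eta}$. Let $E$ range over the $C$-structured functions on $(Y,2Y]$. There is $c=c(k,C)>0$ such that:
\begin{enumerate}
\item[(i)] $\langle\gamma,E\rangle\ll R^{-c}$ for every $R$-block $\gamma$ with $R^{2^k+1}\le Y_0$;
\item[(ii)] $\langle\nu+\Lambda_w,|E|\rangle\ll\|E\|_1^c$ if $Y$ is large in terms of $w$;
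\item[(iii)] $\lim_{w\to\infty}\limsup_{Y\to\infty}\sup_E|\langle\Lambda-\Lambda_w,E\rangle|=0$.
\end{enumerate}
The implied constants depend only on $k$ and $C$.
\end{lemma}

\begin{proof}
The value of $c$ may decrease during the proof.

(i) Let $\gamma'=\gamma1_{|\gamma|\le R^\varepsilon}$. Lemma~\ref{block}(i), with $K$ large, gives $\|\gamma-\gamma'\|_1\ll1/R$. So $[\gamma']\ll R^{-2^{-k-1}}$ by Lemma~\ref{block}(iii). Now apply \eqref{str} to $R^{-\varepsilon}\gamma'$ with $\varepsilon$ small.

(ii) The function $E^2$ is structured by Lemma~\ref{alg}. We bound the terms $r\le R$ of the expansions \eqref{selb} trivially and the others by (i). This gives
\[
\langle\nu+\Lambda_w,E^2\rangle\ll R^2\|E\|_1+R^{-c}\qquad(R\ge1).
\]
In the same way $\langle\nu+\Lambda_w,1\rangle\ll1$. Optimize $R$ and use the Cauchy--Schwarz inequality.

(iii) In what follows, upper limits are taken as $Y\to\infty$, uniformly in $E$. By (i) and \eqref{selb},
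\begin{equation}\label{nuw}
\limsup|\langle\nu-\Lambda_w,E\rangle|\ll w^{-c}.
\end{equation}
Lemma~\ref{alg}(i) provides $\phi_i\in2^{C'i}\cT$ with $\|E-\phi_i\|_1\le2^{-i}$, for each fixed $i\ge1$ and large $Y$. Apply Lemma~\ref{tech} to a multiple of $\phi_{i+1}-\phi_i$, with $z$ a large fixed power of $2^i$. We get
\[
\limsup\langle\Lambda_w,|\phi_{i+1}-\phi_i|\rangle\ll2^{-i}\log z+2^{C'i}z^{-2^{-k-2}}\ll i2^{-i}.
\]
Sum this over $j\le i<j'$, where $j'$ is so large that $2^{-j'}\log w\le2^{-j}$. As $\Lambda_w\ll\log w$, it follows that
\begin{equation}\label{unifw}
\limsup\langle\Lambda_w,|E-\phi_j|\rangle\ll j2^{-j},\qquad\mbox{uniformly in }w.
\end{equation}
By the Weierstrass theorem and Lemma~\ref{alg}(ii), the function $|E-\phi_j|$ is uniformly within $2^{-j}$ of an $O_j(1)$-structured function. Apply \eqref{nuw} to that function and let $w\to\infty$. We find that \eqref{unifw} also holds with $\nu$ in place of $\Lambda_w$. Finally, $\Lambda\ll_\eta\nu$ on $(Y,2Y]$ except at higher prime powers, which contribute $O(Y^{-1/3})$. Hence
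\[
\limsup|\langle\Lambda-\Lambda_w,E\rangle|\ll_\eta2^{C'j}\limsup\,[\Lambda-\Lambda_w]+j2^{-j}.
\]
Let $w\to\infty$, using Proposition~\ref{mstt} and \eqref{weak}, and then let $j\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{comp}}

Bilinear sums are handled by the following lemma, whose proof occupies the next section.

\begin{lemma}\label{bil}
Let $0<\kappa<\frac12$. There are integers $s(\kappa)$ and $k(\kappa)$, depending only on $\kappa,d,G,\Gamma$, with the following property. If $A\in C^{s(\kappa)}$, there is $C=C(\kappa,A,f)$ such that for all large $N$, all powers of two $M,Y\ge N^\kappa$ with $MY\le N$, and all $a:(M,2M]\to[-1,1]$, the function
\[
E_a(n)=\E_{m\sim M}\,a(m)F_N(mn)
\]
is $C$-structured of order $k(\kappa)$ on $(Y,2Y]$.
\end{lemma}

The roles of $M$ and $Y$ in this lemma may of course be exchanged. Set
\[
\kappa_1=c_0/4,\qquad k_1=k(\kappa_1),\qquad\kappa_2=2^{-k_1-3}\kappa_1,\qquad k_2=k(\kappa_2),
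\]
and $s=\max(s(\kappa_1),s(\kappa_2))$. Let $V\in[N^{\kappa_1},2N^{\kappa_1})$ and $U\in[N^{\kappa_2},2N^{\kappa_2})$ be powers of two, and define $\lambda,\theta$ by \eqref{theta}. Put $\theta'=\theta1_{(U,V]}$ and $\theta''=\theta1_{>V}$. From $\Lambda*\theta=\lambda*\log$ we obtain a smoothed form of Vaughan's identity,
\begin{equation}\label{vaughan}
\Lambda1_{>V}=\lambda*\log-(\Lambda1_{\le V})*\theta-(\Lambda1_{>V})*\theta'-(\Lambda1_{>V})*\theta''.
\end{equation}
Write $\Sigma(\beta)=\sum_{n\le N}\beta(n)F(n)$. We fix $w$ and let $N\to\infty$. The functions $\Lambda1_{\le V}$ and $(\Lambda_w1_{\le V})*\theta'$ are supported in $[1,V^2]$ and contribute $o(N)$. So \eqref{vaughan} gives
\[
\Sigma(\Lambda-\Lambda_w)=\Sigma_1-\Sigma_2-\Sigma_3+o(N),
\]
where
\begin{align*}
\Sigma_1&=\Sigma(\lambda*\log-\Lambda_w)-\Sigma\big((\Lambda1_{\le V})*\theta\big)-\Sigma(\Lambda_w*\theta'),\\
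\Sigma_2&=\Sigma\big((\Lambda1_{>V})*\theta''\big),\qquad\Sigma_3=\Sigma\big(((\Lambda-\Lambda_w)1_{>V})*\theta'\big).
\end{align*}

\subsection{Evaluation of $\Sigma_1$}
We have
\[
(\Lambda1_{\le V})*\theta=1*(\Lambda1_{\le V})*\lambda,\qquad\Lambda_w*\theta'=1*\beta_w*\theta',
\]
where $\beta_w(l)=\frac W{\varphi(W)}\mu(l)1_{l\mid W}$. By \eqref{conv}, Lemma~\ref{sieve}(ii) and the bound $\sum_{l\le V}(r,l)/l\ll\tau(r)\log N$, estimate \eqref{negl} applies to both functions. Next,
\[
\lambda*\log=\theta\log-1*(\lambda\log).
\]
Here $\Sigma(\theta\log)=o(N)$ by \eqref{negl} and partial summation. By Lemma~\ref{sieve}(ii) and \eqref{selb}, the Ramanujan coefficients of $-1*(\lambda\log)-\Lambda_w$ are $o(1)$ for $r\le w$, and are $O(r^{\varepsilon-1})$ for all $r$, uniformly in $w$. Lemma~\ref{typeI} now gives
\[
\Sigma_1\ll Nw^{-c_0/2}+o(N).
\]

\subsection{Evaluation of $\Sigma_2$}
Split the sum into dyadic ranges $m\sim M$, $n\sim Y$, with $M,Y\ge V$ and $MY\le N$. Note that
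\begin{equation}\label{dyadic}
\sum_{MY\le N}MY\ll N\log N.
\end{equation}
One range contributes $MY\langle\theta,E\rangle$, where $E(m)=\E_{n\sim Y}\Lambda(n)F_N(mn)$. By Lemma~\ref{bil}, $E/\log N$ is $O(1)$-structured of order $k_1$ on $(M,2M]$. The expansion of $\theta$ involves only $r\le U^2$, and $(U^2)^{2^{k_1}+1}\le V^{3/4}$. Lemmas~\ref{sieve}(ii) and~\ref{transfer}(i) therefore give $\langle\theta,E\rangle\ll\log^{-9}N$. Hence $\Sigma_2=o(N)$.

\subsection{Evaluation of $\Sigma_3$}
Now $U\le M<V\le Y$ and $MY\le N$, and we use the order $k_2$. One range contributes $MY\langle\theta,E\rangle$, where
\[
E(m)=\E_{n\sim Y}(\Lambda-\Lambda_w)(n)F_N(mn)\ll1.
\]
For $|a|\le1$ we have $\langle a,E\rangle=\langle\Lambda-\Lambda_w,E_a\rangle$, and $E_a$ is $C$-structured by Lemma~\ref{bil}. Taking for $a$ the sign of $E$ and using Lemma~\ref{transfer}(iii), we get
\begin{equation}\label{small}
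\lim_{w\to\infty}\limsup_{N\to\infty}\ \sup_{M,Y,x}\|E\|_1=0.
\end{equation}
Lemma~\ref{bil} with $M$ and $Y$ exchanged gives $\|E_a\|_1\le C([a]+M^{-1})^{1/C}$. So Lemma~\ref{transfer}(ii), with $\eta=2^{-k_2-3}$, yields
\[
\langle a,E\rangle\ll\|E_a\|_1^c+Y^{-1/3}\ll([a]+M^{-1})^{c'}
\]
for some $c'>0$. Thus $E$ is itself structured, with a constant independent of $w$.

Let $\eta>0$ be small. If $m\sim M$ has no prime factor up to $M^\eta$, then $|\theta(m)|\le2^{2/\eta}$, and so $|\theta(m)|\log N\ll_\eta\nu_{M^\eta}(m)$. Lemma~\ref{sieve}(i) deals with the other $m$. By Lemma~\ref{transfer}(ii),
\[
|\langle\theta,E\rangle|\log N\le O(\eta)+O_\eta(\|E\|_1^{c''})
\]
for some $c''>0$. Sum this using \eqref{dyadic}, apply \eqref{small}, and let $\eta\to0$. We obtain
\[
\lim_{w\to\infty}\limsup_{N\to\infty}\ \sup_x|\Sigma_3|/N=0,
\]
and Theorem~\ref{comp} follows.

\section{Proof of Lemma~\ref{bil}}

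\subsection{A normal form at many scales}
Let $s_0$ be a positive integer, to be chosen in \S\S~\ref{ss62}. For a function $\fa$ on $\T^d$ put
\[
\|\fa\|_*=\sum_{\xi\in\Z^d}(1+|\xi|)^{s_0}|\widehat\fa(\xi)|,
\]
where $|\xi|$ is the maximum norm. This norm is submultiplicative and translation invariant. It is finite on $C^{s(\kappa)}$ with $s(\kappa)=s_0+d+1$. We say that $\fa$ has \emph{width} $\delta$ if $\widehat\fa(\xi)=0$ whenever $\|\xi\cdot\alpha\|>\delta$. Widths add under multiplication, and every function has width $1$.

\begin{lemma}\label{nf}
There is $C_0\ge1$, depending only on $G$, with the following property. Let $K\ge2$, and let $\fa:\T^d\to\fg$ have width $\delta$ and $\|\fa\|_*\le K$. Then
\[
\exp\fa(t)=\exp\fu(t)\,\exp\fa'(t)\,\exp(-\fu(t+\alpha)),
\]
where $\fa',\fu:\T^d\to\fg$ have widths $1/K$ and $C_0\delta$ respectively, and $\|\fa'\|_*,\|\fu\|_*\le K^{C_0}$.
\end{lemma}

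\begin{proof}
Split $\fg$ into subspaces complementary to the successive terms of its lower central series. By the Baker--Campbell--Hausdorff formula, the $j$th component of the equation reads
\[
\fa'_{[j]}(t)=b_j(t)+\fu_{[j]}(t+\alpha)-\fu_{[j]}(t).
\]
Here $b_j$ is a fixed polynomial in $\fa(t)$ and in the components of $\fu(t)$, $\fu(t+\alpha)$ of index less than $j$. We solve for $j=1,2,\dots$ in turn, by
\[
\fa'_{[j]}(t)=\sum_{\|\xi\cdot\alpha\|\le1/K}\widehat b_j(\xi)e(\xi\cdot t),\qquad
\fu_{[j]}(t)=\sum_{\|\xi\cdot\alpha\|>1/K}\frac{\widehat b_j(\xi)e(\xi\cdot t)}{1-e(\xi\cdot\alpha)}.
\]
Then $\|\fa'_{[j]}\|_*\le\|b_j\|_*$ and $\|\fu_{[j]}\|_*\le K\|b_j\|_*$, and $\fu_{[j]}$ has the width of $b_j$. The assertions follow by induction on $j$.
\end{proof}

Put $\vartheta=\kappa/(1000d)$. Let $L$ be an integer with $L_0\le L\le N^{\vartheta/4}$, where $L_0$ is large in terms of $\kappa$, $A$ and $f$. Define
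\[
K_0=L^{4/\vartheta},\qquad K_{i+1}=K_i^{2C_0},\qquad T_i=K_i^\vartheta,
\]
and let $I\ge1$ be the least index with $K_I\ge N^4$. Thus $T_i\ge T_0=L^4$ and $K_0K_1\cdots K_i\le K_i^2$.

Starting from $\fa_0=\log A$, apply Lemma~\ref{nf} to $\fa_i$ with $K=K_{i+1}$, and call the results $\fa_{i+1}$ and $\fu_i$. Then $\|\fa_i\|_*\le K_{i+1}$ and $\|\fu_i\|_*\le K_{i+2}$. For $i\ge1$, $\fa_i$ has width $1/K_i$ and $\fu_i$ has width $C_0/K_i$. With $A_I=\exp\fa_I$ we obtain
\begin{equation}\label{iter}
A^{(n)}(t)=g(t)\,A_I^{(n)}(t)\,\exp(-\fu_{I-1}(t+n\alpha))\cdots\exp(-\fu_0(t+n\alpha)),
\end{equation}
where $g(t)\in G$ does not depend on $n$.

\subsection{Steps along which the orbits are polynomial}\label{ss62}
Let
\[
\cR_0=\{\xi\in\Z^d:|\xi|\le T_0\},\qquad\cR_i=\{\xi\in\Z^d:|\xi|\le T_i,\ \|\xi\cdot\alpha\|\le C_0/K_i\}\quad(i\ge1),
\]
and
\[
\cH_i=\{h\in\Z:\|h\xi\cdot\alpha\|\le T_i^{-1/2}\mbox{ for all }\xi\in\cR_i\},\qquad\cH=\bigcap_{0\le i<I}\cH_i.
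\]

\begin{lemma}\label{poly}
There are $s_0$ and $D$, depending only on $\kappa,d,G$, such that the following holds. For every $h\in\cH\cap[1,N]$ and $t\in\T^d$ there is $P:\Z\to G$, with polynomial entries of degree at most $D$, such that
\[
|P(j)^{-1}A^{(jh)}(t)-1|\le1/L\qquad(1\le j\le L).
\]
\end{lemma}

\begin{proof}
Put $g_i(j)=\exp(-\fu_i(t+jh\alpha))$ for $i<I$, and $g_I(j)=A_I^{(jh)}(t)$.

Let $i<I$. The frequencies of $\fu_i$ outside $\cR_i$ have $|\xi|>T_i$, so they contribute at most $K_{i+2}T_i^{-s_0}$. For $\xi\in\cR_i$ we have $j\|h\xi\cdot\alpha\|\le T_i^{-1/4}$. So $e(jh\xi\cdot\alpha)$ is within $O(T_i^{-s_0})$ of a Taylor polynomial in $j$ of degree less than $4s_0$. Taking real parts, we approximate $-\fu_i(t+jh\alpha)$ within $O(K_{i+2}T_i^{-s_0})$ by a $\fg$-valued polynomial of that degree. Let $p_i(j)$ be its exponential.

For $0\le n\le N^2$, the frequencies of $\fa_I$ satisfy $n\|\xi\cdot\alpha\|\le N^2/K_I\le T_I^{-1/4}$. So $\fa_I(t+n\alpha)$ is within $O(K_{I+1}T_I^{-s_0})$ of a $\fg$-valued polynomial $Q(n)$ of degree less than $4s_0$. Put
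\[
p_I(j)=\exp Q(0)\exp Q(1)\cdots\exp Q(jh-1).
\]

For every $i\le I$, the entries of $p_i(j)$ on the $l$th superdiagonal are polynomials in $j$ of degree at most $4s_0l$. For $p_I$ this follows by induction on $l$, since summation raises the degree by one. The matrices with this property form a group. So the products $P_i=p_i\cdots p_0$ have degree bounded independently of $I$.

By the facts on unitriangular matrices in \S\S~3.1, there is $C_1$, depending only on $G$, such that for $j\le L$ and $i\le I$,
\[
|g_i(j)^{\pm1}|,\ |p_i(j)^{\pm1}|\le K_i^{C_1},\qquad|g_i(j)-p_i(j)|\le K_i^{C_1}T_i^{-s_0}.
\]
Telescoping gives
\[
|P_I^{-1}g_I\cdots g_0-1|=\Big|\sum_{i=0}^IP_i^{-1}(g_i-p_i)g_{i-1}\cdots g_0\Big|\le\sum_{i=0}^IK_i^{5C_1-\vartheta s_0}.
\]
Choose $s_0=\lceil(5C_1+1)/\vartheta\rceil$. Then the last sum is at most $2/K_0\le1/L$, and by \eqref{iter} we may take $P=g(t)P_I$.
\end{proof}

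\subsection{Dilates of the set of steps}
The density of $\cH$ may be a negative power of $N$. Nevertheless most of its dilates escape any given set whose density is a fixed negative power of $L$.

\begin{lemma}\label{spread}
There is an integer $H\in[Y_0,Y^{7/8}]$ with the following property. If $\cQ\subset[1,H]$ has at most $HL^{-110d}$ elements, then for all but $O(M/L)$ integers $m\sim M$ there is an integer $q\in[1,H]\setminus\cQ$ with $mq\in\cH$.
\end{lemma}

\begin{proof}
\emph{Step 1: a positive definite weight.} Fix a smooth even $\Psi:\R\to[0,1]$, supported in $[-1,1]$, with $\Psi(0)=1$ and $\widehat\Psi\ge0$. Define
\[
\Psi_0(\xi)=\prod_{l=1}^d\Psi\Big(\frac{\xi_l}{T_0^2}\Big),\qquad
\Psi_i(\xi)=\Psi\Big(\frac{K_i\|\xi\cdot\alpha\|}{T_i}\Big)\prod_{l=1}^d\Psi\Big(\frac{\xi_l}{T_i^2}\Big)\quad(1\le i<I).
\]
These are products of positive definite functions on $\Z^d$. Let $\sigma_i=\sum_\xi\Psi_i(\xi)\delta_{\xi\cdot\alpha}$, a measure on $\T$. Then $\sigma_i\ge\delta_0$, and $\widehat\sigma_i(h):=\int e(hy)\dd\sigma_i(y)\ge0$ for all $h\in\Z$.

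For $\xi_0\in\cR_i$, the differences of $\Psi_i$ of order $B$ in the direction $\xi_0$ are $O_B(T_i^{-B})$. Summation by parts gives $\|h\xi_0\cdot\alpha\|^B\,\widehat\sigma_i(h)\ll_BT_i^{2d-B}$. With $B=4d+2$ we get
\begin{equation}\label{conc}
\widehat\sigma_i(h)\ll T_i^{-1}\qquad(h\notin\cH_i).
\end{equation}

Let $\sigma$ be the convolution of $\sigma_0,\dots,\sigma_{I-1}$, and let $\Xi$ be its support. Each $\sigma_i$ has mass at most $T_i^{3d}$ and at most $T_i^{3d}$ atoms. As $K_{I-1}<N^4$,
\begin{equation}\label{mass}
\sigma(\T),\ |\Xi|\le N^{24d\vartheta}\le N^{\kappa/40}.
\end{equation}
For $i\ge1$ the atoms of $\sigma_i$ lie within $K_i^{-1/2}$ of $0$. Given $R\ge1$, the indices $i\ge1$ with $K_i>R^4$ therefore move a point by at most $2R^{-2}$ in total. Counting the atoms for the other indices, we find that
\begin{equation}\label{thin}
\mbox{$\Xi$ is covered by at most $L^{12d}R^{1/2}$ arcs of length $4R^{-2}$.}
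\end{equation}

Put $\rho(\delta)=\sigma\{y:\|y\|\le\delta\}\ge1$. For $\delta\le\frac12$, the function $\Delta(y)=\max(0,1-\|y\|/\delta)$ has non-negative Fourier coefficients. Since $\widehat\sigma\ge0$, we have $\int\Delta(y-y_0)\dd\sigma\le\int\Delta\dd\sigma$ for every $y_0$. Hence
\begin{equation}\label{arcs}
\mbox{every arc of length $O(\delta)$ has $\sigma$-measure $O(\rho(\delta))$.}
\end{equation}

\emph{Step 2: a random step.} Choose the integer $H\in[1,Y^{7/8}]$ which maximizes $H^{1/2}\rho(1/(HM))$, and put $\rho_0=\rho(1/(HM))$. By \eqref{mass}, $H\ge\lfloor Y^{7/8}\rfloor N^{-\kappa/20}\ge Y_0$. Also
\begin{equation}\label{max}
\rho\big(1/(qM)\big)\le(H/q)^{1/2}\rho_0\qquad(1\le q\le H).
\end{equation}
For $m\sim M$ define a symmetric probability measure on the integers $|q|<H$ by
\[
\PP_m(q)=\frac1{Z_m}\Big(1-\frac{|q|}H\Big)\widehat\sigma(mq),\qquad Z_m=\int\mathcal F_H(my)\dd\sigma(y),
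\]
where $\mathcal F_H\ge0$ is the Fej\'er kernel. By \eqref{arcs}, $Z_m\gg H\rho(1/(4HM))\gg H\rho_0$. In particular $\PP_m(0)\ll N^{\kappa/40}/H\ll1/L$.

Since $\sigma_i\ge\delta_0$, omitting the factor $\sigma_i$ from $\sigma$ does not increase $Z_m$. So \eqref{conc} gives $\PP_m\{q:mq\notin\cH_i\}\ll T_i^{-1}$, and therefore $\PP_m\{q:mq\notin\cH\}\ll1/L$. If the conclusion fails for $m$, then every $q$ satisfies $q=0$, $mq\notin\cH$ or $|q|\in\cQ$. It thus remains to prove that
\begin{equation}\label{goal}
\E_{m\sim M}\,\PP_m(\cQ)\ll1/L.
\end{equation}

\emph{Step 3: averaging over $m$.} Let $\Phi\ge1_{[1,2]}$ be a non-negative Schwartz function whose Fourier transform is supported in $[-1,1]$. As $\widehat\sigma\ge0$, Poisson summation gives, for $1\le q\le H$,
\[
\E_{m\sim M}\,\widehat\sigma(mq)\le\frac1M\sum_{m\in\Z}\Phi\Big(\frac mM\Big)\widehat\sigma(mq)\ll\sigma\{y:\|qy\|\le1/M\}.
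\]
Each $y$ counted here is within $1/(qM)$ of a reduced fraction with denominator $r\mid q$. Let $n(r)$ be the number of reduced fractions in $\T$ with denominator $r$ that lie within $1/(rM)$ of $\Xi$. By \eqref{arcs} and \eqref{max},
\begin{equation}\label{marg}
\E_{m\sim M}\,\PP_m(q)\ll(Hq)^{-1/2}\sum_{r\mid q}n(r).
\end{equation}
Fractions with $r\sim R$ are $1/(4R^2)$-separated. So \eqref{thin} and \eqref{mass} give, respectively,
\[
\sum_{r\sim R}n(r)\ll L^{12d}R^{1/2}\quad(R\le M),\qquad\sum_{r\sim R}n(r)\ll N^{\kappa/40}R/M\quad(R>M).
\]
Let $R_0=L^{26d}$. Summed over all $q\le H$, the terms of \eqref{marg} with $r>R_0$ contribute
\[
\ll\sum_{R_0<r\le H}\frac{n(r)}r\ll L^{12d}R_0^{-1/2}+\frac{N^{\kappa/40}\log N}M\ll\frac1L.
\]
Summed over $q\in\cQ$, the terms with $r\le R_0$ contribute $\ll R_0^2(|\cQ|/H)^{1/2}\le1/L$. This proves \eqref{goal}.
\end{proof}

\subsection{Completion of the proof}
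By Lemmas~\ref{poly} and~\ref{cplx}(ii) there is a set $\cV\subset[-1,1]^L$ with $|\cV|\ll L^{C_2}$, where $C_2=C_2(\kappa,d,G,\Gamma)$, having the following property. For every $n\in\Z$ and $h\in\cH\cap[1,N]$, some $v\in\cV$ satisfies
\begin{equation}\label{words}
F(n+jh)=v(j)+O(1/L)\qquad(1\le j\le L).
\end{equation}
Let $k=k(\kappa)$ be an even integer with $k\ge4(C_2+110d+1)$.

Let $|b|\le1$ be supported in $(Y,2Y]$, and suppose that $\|b\|_{U^k}\le L^{-k}$. Take $H$ from Lemma~\ref{spread}. We claim that if some value occurs exactly once among $j_1,\dots,j_k\in[1,L]$, then
\begin{equation}\label{off}
\sum_{q\le H}\sum_n\prod_{i=1}^kb(n+j_iq)\ll HYL^2\|b\|_{U^k}.
\end{equation}
After shifting $n$, the product has the form $b(n)\prod_lb_l(n+u_lq)$. Here $|b_l|\le1$, and there are at most $k-1$ distinct integers $0<|u_l|<L$. Restrict $n$ to a cell $J$, and $q$ to one of at most $2H/Y_0$ intervals $J'$ of length at most $Y_0$. Each form $n+u_lq$ then ranges over an interval of length at most $LY_0$. So we may regard the sum as one over $(\Z/P\Z)^2$, for a prime $P\in[4LY_0,8LY_0]$. Apply \eqref{gvn} to the forms $n$, $q$, $n+u_lq$, with the functions $b1_J$ and $1_{J'}$ in the first two places. The sum is at most $P^2\|b\|_{U^k(J)}$. Summing over $J$ and $J'$ proves \eqref{off}.

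Define
\[
\Theta(q)=\sum_n\max_{v\in\cV}\big|\E_{j\le L}b(n+jq)v(j)\big|,\qquad\cQ=\{1\le q\le H:\Theta(q)>YL^{-1/4}\}.
\]
At most $2Y$ values of $n$ contribute to $\Theta(q)$. We apply H\"older's inequality, replace the maximum by a sum, and expand the $k$th power. Only $O(L^{k/2})$ tuples are not covered by \eqref{off}. Hence
\[
|\cQ|\,YL^{-k/4}\ll\sum_{v\in\cV}\sum_{q\le H}\sum_n\big|\E_{j\le L}b(n+jq)v(j)\big|^k\ll L^{C_2}HYL^{-k/2}.
\]
So $|\cQ|\le HL^{-110d}$, as $L\ge L_0$.

By Lemma~\ref{spread}, for all but $O(M/L)$ values $m\sim M$ there is $q\in[1,H]\setminus\cQ$ with $mq\in\cH$. Note that $mq\le2MY^{7/8}\le N$. For such $m$, \eqref{words} gives
\begin{align*}
\sum_nb(n)F_N(mn)&=\sum_{n\le N/m}\E_{j\le L}\,b(n+jq)F(mn+jmq)+O(LH)\\
&\ll\Theta(q)+Y/L+LH\ll YL^{-1/4}.
\end{align*}
Thus $\langle b,E_a\rangle\ll L^{-1/4}$.

For an arbitrary $|b|\le1$ we take $L=\lfloor\min(\|b\|_{U^k}^{-1/k},N^{\vartheta/4})\rfloor$ and obtain
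\[
\langle b,E_a\rangle\ll\|b\|_{U^k}^{1/(4k)}+N^{-\vartheta/16}.
\]
This bound is trivially true if $L<L_0$. By \eqref{weak} it implies \eqref{str}, and Lemma~\ref{bil} is proved.

\section{Proof of Theorems~\ref{pnt} and~\ref{minimal}}

By the classical prime number theorem, the average in \eqref{avg} differs by $o(1)$, uniformly in $x$, from
\[
\mathcal P_Nf(x)=\frac1N\sum_{n\le N}\Lambda(n)f(S^nx).
\]
Let $G=G_1\supset G_2\supset\cdots$ be the lower central series. Let $\X_0$ be a point and $\X_j=\T^d\times\Gamma G_j\backslash G$ for $j\ge1$. These factors form a finite tower ending at $\X$. Each $\X_j\to\X_{j-1}$ is a principal bundle for a torus $Z_j$ whose action commutes with $S$.

\begin{lemma}\label{eigen}
Let $\fm$ be an ergodic $S$-invariant probability measure. Only finitely many roots of unity are eigenvalues of $(\X,S,\fm)$. If $\fm=\vol$, the only one is $1$.
\end{lemma}

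\begin{proof}
We go up the tower. Let $Z'\subset Z_j$ be the closed subgroup preserving the image of $\fm$ on $\X_j$. If $x$ and $zx$ are both generic for this measure, then $z\in Z'$. So every $Z'$-invariant $L^2$-function comes from $\X_{j-1}$. Since eigenvalues are simple, $Z'$ acts on the eigenfunction with eigenvalue $\zeta$ through a character $\chi_\zeta$. The map $\zeta\mapsto\chi_\zeta$ is a homomorphism, and its kernel consists of eigenvalues of $\X_{j-1}$. It sends roots of unity into the torsion subgroup of the dual of $Z'$, which is finite. If $\fm=\vol$, then $Z'=Z_j$ and this subgroup is trivial.
\end{proof}

\subsection{The ergodic case}
By Lemma~\ref{eigen}, $\vol$ is ergodic for every power $S^W$. Furstenberg's argument \cite{Fu} shows that $S^W$ is uniquely ergodic. Indeed, suppose that it is so on $\X_{j-1}$. The set of points of $\X_j$ that are generic for Haar measure is $Z_j$-invariant and of full Haar measure. So it has full measure for every invariant measure, which gives unique ergodicity on $\X_j$.

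Consequently $N^{-1}\sum_{n\le N}\Lambda_w(n)f(S^nx)\to\int f\dd\vol$ uniformly in $x$, for each $w$. Theorem~\ref{pnt} now follows from Theorem~\ref{comp}.

\subsection{The minimal case}
As $\X$ is connected, all powers $S^W$ are minimal.

(i) Let $f\ge0$ be continuous, nonzero and supported in $O$. Suppose that $\mathcal P_Nf(x)\to0$ along a subsequence. Let $\widehat\Z$ be the profinite completion of $\Z$. Along a further subsequence, the empirical measures of $(S^nx,n)$, $n\le N$, converge to a measure $\mathfrak n$ on $\X\times\widehat\Z$, invariant under $(x,n)\mapsto(Sx,n+1)$. Theorem~\ref{comp} gives $\int f\otimes\Lambda_w\dd\mathfrak n\to0$ as $w\to\infty$. By Fatou's lemma, some ergodic component $\mathfrak n'$ satisfies
\begin{equation}\label{fatou}
\liminf_{w\to\infty}\int f\otimes\Lambda_w\dd\mathfrak n'=0.
\end{equation}
Let $\fm$ be its projection to $\X$. The conditional expectation of $e(bn/r)$ on $\X$ is zero unless $e(b/r)$ is an eigenvalue of $\fm$. By Lemma~\ref{eigen} and \eqref{selb}, the integral in \eqref{fatou} is therefore constant for large $w$. It is also positive. Indeed, the restriction of $\mathfrak n'$ to $n\equiv1\pmod W$ projects to a nonzero $S^W$-invariant measure, which has full support. This contradicts \eqref{fatou}.

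(ii) Since $\vol$ is not ergodic, there are invariant probability measures $\fm_1,\fm_2$ and a real $f\in C(\X)$ with $\int f\dd\fm_1-\int f\dd\fm_2=1$. Suppose that $\mathcal P_Nf$ converges on a non-meagre set. Then for some $N_0$ the closed set
\[
\{x:|\mathcal P_Nf(x)-\mathcal P_{N_0}f(x)|\le\tfrac1{10}\mbox{ for all }N\ge N_0\}
\]
has an interior point. So there are a nonempty open set $O$ and $c\in\R$ with $|\mathcal P_Nf-c|\le\frac15$ on $O$ for all $N\ge N_0$. By Theorem~\ref{comp}, for some $w$,
\[
\limsup_{N\to\infty}\Big|\frac1N\sum_{n\le N}\Lambda_w(n)f(S^nx)-c\Big|\le\frac13\qquad(x\in O).
\]
The left side is $S^W$-invariant, so by minimality the inequality holds on all of $\X$. Integrating it gives $|\int f\dd\fm_i-c|\le\frac13$ for $i=1,2$, a contradiction. Theorem~\ref{minimal} is proved.

\section{A technical lemma}

We return to the notation of Section~\ref{s2}. The following lemma was used for \eqref{unifw}. Its point is that the bound does not depend on $w$. As in Tao's work \cite{Tao}, we use concentration of measure with respect to the residues modulo different primes.

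\begin{lemma}\label{tech}
Let $z,w\ge2$ be integers, and let $Y$ be large in terms of $z,w,k$. Then for all $\phi\in\cT$,
\[
\langle\Lambda_w,|\phi|\rangle\ll_k\|\phi\|_1\log z+z^{-2^{-k-2}}.
\]
\end{lemma}

\begin{proof}
Put $\beta=2^{-k-1}$. Since $\Lambda_z\ll\log z$, we may assume $w>z$. By dyadic telescoping it suffices to prove
\begin{equation}\label{step}
\langle\Lambda_{z'}-\Lambda_z,|\phi|\rangle\ll z^{-\beta}\log z\qquad(z<z'\le2z).
\end{equation}

Let $\cW$ be the set of $v\in[-1,1]^z$ such that $|\E_{j\le z}g(j)v(j)|\le C_k\|g\|_{U^k([1,z])}$ for all real $g$, where $C_k$ is a large constant. We first show that $(\phi(n+j))_{j\le z}\in\cW$ whenever $n+1,\dots,n+z$ lie in one cell. By convexity we may take $\phi$ to be a dual function. In its definition, shift $h$ by $u\in[1,z]^k$ and average over $u$. For fixed $h$ we are led to
\[
z^{-k-1}\sum_{j,u}(g1_{[1,z]})(j)\prod_{\omega\ne0}g'_\omega(j+\omega\cdot u)\prod_{i=1}^k1_{[1,z]}(u_i),\qquad|g'_\omega|\le1,
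\]
where the variables may be taken in $\Z/2kz\Z$. Substitute $j=x_1+\dots+x_k$ and $u_i=y_i-x_i$. For fixed $y$, each factor other than $g1_{[1,z]}$ is independent of some $x_i$. The Gowers--Cauchy--Schwarz inequality for box norms gives the claim.

Let $g(1),\dots,g(z)$ be independent standard Gaussian variables. Cubes with distinct vertices have expectation zero, so $\E\|g\|_{U^k([1,z])}^{2^k}\ll1/z$. Hence
\[
\E\sup_{v\in\cW}\sum_{j\le z}g(j)v(j)\ll z^{1-2\beta}.
\]
By Sudakov's inequality \cite[Theorem 13.4]{BLM}, the left side is $\gg\delta\sqrt{\log|\cW'|}$ for every $\cW'\subset\cW$ that is $\delta$-separated in the Euclidean norm. Take $\cW'$ maximal with $\delta=z^{1/2-\beta}$. Then $\log|\cW'|\ll z^{1-2\beta}$, and every $v\in\cW$ satisfies $\E_j|v(j)-v'(j)|\le z^{-\beta}$ for some $v'\in\cW'$.

Now let $n$ be uniformly distributed modulo $\prod_{p\le z'}p$, and fix its residues modulo the primes $p\le z$. For $v\in\cW$ put
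\[
\Omega_v(n)=\E_{j\le z}(\Lambda_{z'}-\Lambda_z)(n+j)\,|v(j)|.
\]
This is a function of the independent residues modulo the at most $z$ primes in $(z,z']$, and it has mean zero. Changing one residue alters at most two terms, and so alters $\Omega_v$ by $O(z^{-1}\log z)$. The bounded differences inequality \cite[Theorem 6.2]{BLM} gives $\PP(|\Omega_v|>y)\le2\exp(-cy^2z/\log^2z)$ with an absolute $c>0$. A union bound over $\cW'$, followed by approximation, yields
\[
\E_n\sup_{v\in\cW}|\Omega_v(n)|\ll z^{-\beta}\log z.
\]
The function averaged here is periodic and does not depend on $Y$. Averaging the left side of \eqref{step} over shifts by $j\le z$, we bound it by the mean of this function, plus a term that tends to zero as $Y\to\infty$. This proves \eqref{step} and the lemma.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFK} A. Avila, B. Fayad and A. Kocsard, On manifolds supporting distributionally uniquely ergodic diffeomorphisms, \emph{J. Differential Geom.} 99 (2015).
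\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.
\bibitem{CG} L. Corwin and F. P. Greenleaf, \emph{Representations of Nilpotent Lie Groups and Their Applications, Part I}, Cambridge University Press, 1990.
\bibitem{Faveri} A. de Faveri, M\"obius disjointness for $C^{1+\varepsilon}$ skew products, \emph{Int. Math. Res. Not.} (2022); arXiv:2002.01076.
\bibitem{Fu} H. Furstenberg, Strict ergodicity and transformation of the torus, \emph{Amer. J. Math.} 83 (1961), 573--601.
\bibitem{Gow} W. T. Gowers, Decompositions, approximate structure, transference, and the Hahn--Banach theorem, \emph{Bull. Lond. Math. Soc.} 42 (2010).
\bibitem{GKM} A. Granville, D. Koukoulopoulos and J. Maynard, Sieve weights and their smoothings, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).
\bibitem{GT2} B. Green and T. Tao, Linear equations in primes, \emph{Ann. of Math.} 171 (2010), 1753--1850.
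\bibitem{GT} B. Green and T. Tao, The M\"obius function is strongly orthogonal to nilsequences, \emph{Ann. of Math.} 175 (2012), 541--566.
\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.
\bibitem{HLW} W. Huang, J. Liu and K. Wang, M\"obius disjointness for skew products on a circle and a nilmanifold, \emph{Discrete Contin. Dyn. Syst.} 41 (2021); arXiv:1907.01735.
\bibitem{HWY} W. Huang, Z. Wang and X. Ye, Measure complexity and M\"obius disjointness, \emph{Adv. Math.} 347 (2019).
\bibitem{KLR1} A. Kanigowski, M. Lema\'nczyk and M. Radziwi\l\l, Rigidity in dynamics and M\"obius disjointness, \emph{Fund. Math.} 255 (2021).
\bibitem{KLR2} A. Kanigowski, M. Lema\'nczyk and M. Radziwi\l\l, Prime number theorem for analytic skew products, \emph{Ann. of Math.} 199 (2024); arXiv:2004.01125.
\bibitem{LM} Y.-K. Lau and J. Ma, M\"obius Disjointness Conjecture for a skew product on a circle and the Heisenberg nilmanifold, arXiv preprint, February 2026.
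\bibitem{LS} J. Liu and P. Sarnak, The M\"obius function and distal flows, \emph{Duke Math. J.} 164 (2015).
\bibitem{MSTT} K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen, Higher uniformity of arithmetic functions in short intervals I. All intervals, \emph{Forum Math. Pi} 11 (2023); arXiv:2204.03754.
\bibitem{RR} O. Ramar\'e and I. Z. Ruzsa, Additive properties of dense subsets of sifted sequences, \emph{J. Th\'eor. Nombres Bordeaux} 13 (2001).
\bibitem{Sarnak} P. Sarnak, \emph{Three lectures on the M\"obius function, randomness and dynamics}, lecture notes, Institute for Advanced Study.
\bibitem{Tao} T. Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, \emph{Forum Math. Pi} 4 (2016).
\bibitem{Ter} J. Ter\"av\"ainen, Quantitative Gowers uniformity of the primes in intervals of length $X^{5/8+\varepsilon}$, arXiv:2610.03707.
\bibitem{Wang} Z. Wang, M\"obius disjointness for analytic skew products, \emph{Invent. Math.} 209 (2017).
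\bibitem{Zhao} Y. Zhao, An arithmetic transference proof of a relative Szemer\'edi theorem, \emph{Math. Proc. Cambridge Philos. Soc.} 156 (2014).
\end{thebibliography}
\end{document}
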